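# Biased polynomials have polylogarithmic strong rank in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:\mathbb F_p^n\to\mathbb F_p$ have degree $d$ and bias at least $p^{-s}$, where $s\ge1$. We prove that, up to a polynomial of lower degree, $f$ is a sum of $O_d(s^{3^d})$ products $GH$ of nonconstant polynomials with $\deg G+\deg H\le d$. There is no restriction on the prime $p$. For $d\le5$ we obtain the optimal bound $O(s)$. Hatami proved such a decomposition for $d<p+4$ with Ackermann-type bounds, and good bounds were known only for $p>d$ or $d\le3$. Our result answers both of his open problems and gives a polylogarithmic bound in the Kaufman–Lovett theorem.

## 1. Introduction

Let $p$ be a prime, $\mathbb F=\mathbb F_p$, and $e(t)=\exp(2\pi i t/p)$. Polynomials are regarded as functions, and the degree is that of the reduced representative. Put $\operatorname{bias}(f)=|\mathbb E_x\,e(f(x))|$.

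Following Hatami [H], the *strong rank* $\operatorname{srk}_d(f)$ of a polynomial of degree at most $d$ is the least $r$ such that
$$f=\sum_{i=1}^rG_iH_i+Q,\qquad G_i,H_i\text{ nonconstant},\quad \deg G_i+\deg H_i\le d,\quad \deg Q<d .$$

### Previous results

Suppose that $\operatorname{bias}(f)\ge\delta$.

* Green and Tao [GT] (for $p>d$) and Kaufman and Lovett [KL] (for all $p$) showed that $f$ is some function of boundedly many polynomials of lower degree. Their bounds are of Ackermann type.
* Haramaty and Shpilka [HS] bounded the strong rank by $\operatorname{polylog}(1/\delta)$ for $d=3$ and by $\operatorname{poly}(p/\delta)$ for $d=4$.
* Hatami [H] bounded the strong rank when $d<p+4$, and hence for all quintics, using polynomial regularity lemmas. He asked whether biased sextics over $\mathbb F_2$ have bounded strong rank (Open Problem 1). He also asked whether the outer function in [KL] can be taken to have degree $O_d(1)$ (Open Problem 2).
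* For multilinear forms, Janzer [J] and Milićević [M1] bounded partition rank polynomially in analytic rank. After work of Cohen–Moshkovitz [CM] and Moshkovitz–Zhu [MZ1], Chen and Ye [CY] recently proved a linear bound over all finite fields. This gives $\operatorname{srk}_d(f)=O_d(\log_p(1/\delta))$ when $p>d$ or $d\le3$.

The usual passage from multilinear forms to polynomials divides by $d!$, and its conclusion is false in small characteristic. The elementary symmetric quartic $S_4$ over $\mathbb F_2$ has unbounded strong rank, although its $4$-linear form has partition rank at most $3$ [GT, LMS]. To my knowledge, [HS] and [H] have remained the best results on strong rank when $d\ge4$ and $p\le d$.

### New results

Implied constants depend only on $d$ unless stated otherwise. Put
$$c_d=\begin{cases}1&d\le5,\\ 3^d&d\ge6,\end{cases}\qquad c_d'=c_2c_3\cdots c_d,\qquad \kappa=\lfloor d/2\rfloor .$$
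In the next three statements, $p$ is any prime, $d\ge2$, $s\ge1$, and $f:\mathbb F_p^n\to\mathbb F_p$ has degree at most $d$ and $\operatorname{bias}(f)\ge p^{-s}$.

**Theorem 1.** $\operatorname{srk}_d(f)=O(s^{c_d})$.

Thus $f$ is a *quadratic* function of $O(s^{c_d})$ polynomials of lower degree. This answers both of Hatami's problems. We can also remove the uncontrolled term $Q$.

**Theorem 2.** There are a point $x_0$ and polynomials $G_i,H_i$ for $1\le i\le R$, with $R=O(s^{c'_d})$, such that
$$f=f(x_0)+\sum_{i=1}^RG_iH_i,\qquad G_i(x_0)=0,\quad \deg G_i\le\kappa,\quad \deg G_i+\deg H_i\le d .$$

**Corollary 3.** If $d\ge4$, then $f$ is constant on an affine subspace of dimension at least $\Omega\big((n/s^{c'_d})^{1/(\kappa-1)}\big)-1$.

The exponent $1/(\kappa-1)$ was obtained in [H] for $d<p+4$. In general only the exponent $1/(d-2)$ was known [CT]. For quintics, Corollary 3 shows that an affine disperser for dimension $k$ has bias $p^{-\Omega(m/k)}$ on every affine subspace of dimension $m\ge Ck$, where $C$ is an absolute constant.

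Section 7 shows that Theorem 1 is optimal for $d\le5$, and that the exponent of $n$ in Corollary 3 is optimal for all $d\ge4$. I do not know whether Theorem 1 holds with a linear bound in every degree.

### Method

The proof has two parts. First we show that a single divided power is the only obstruction to turning a partition-rank decomposition into a product decomposition (Theorem 4). The quartic $S_4$ is the simplest instance of this obstruction. Second, we show that a polynomial whose leading form is a divided power of a high-rank form has very small bias, whatever its lower-order terms (Proposition 10).

## 2. Preliminaries

Let $V$ be a finite-dimensional vector space over $\mathbb F$, and let $\mathcal T_k=\mathcal T_k(V)$ be the space of $k$-linear forms on $V$. We write $x_I=(x_i)_{i\in I}$, listed in increasing order of $i$.

For $k\ge2$, the *partition rank* $\operatorname{PR}(T)$ of $T\in\mathcal T_k$ is the least number of multilinear products $a(x_I)b(x_{[k]\setminus I})$, with $\emptyset\ne I\subsetneq[k]$, whose sum is $T$. The *analytic rank* is $\operatorname{AR}(T)=-\log_p\operatorname{bias}(T)$.

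We quote two results.

**Chen–Ye [CY, Theorem 1.1].** For every $k\ge2$ there is $C_k$ such that $\operatorname{AR}(T)\le\operatorname{PR}(T)\le C_k\operatorname{AR}(T)$ for every $k$-linear form $T$ over every finite field.

**Warning [W].** If polynomials on $\mathbb F^N$ have a common zero and their degrees sum to $D$, then they have at least $p^{N-D}$ common zeros.

Using [M1] in place of [CY] gives Theorems 1 and 2 and Corollary 3 with larger exponents of $s$, still depending only on $d$.

Write $D_yF(x)=F(x+y)-F(x)$. For any function $F:V\to\mathbb F$ and subspaces $W_1,\dots,W_k\subseteq V$, repeated use of Cauchy–Schwarz gives
$$\operatorname{bias}(F)^{2^k}\le \mathbb E_{x\in V,\ y_i\in W_i}\ e\big(D_{y_1}\cdots D_{y_k}F(x)\big).\tag{1}$$

### Leading forms

Symmetric multilinear forms constitute a commutative graded algebra under the shuffle product
$$(ab)(x_1,\dots,x_{k+l})=\sum_{|I|=k}a(x_I)\,b(x_{[k+l]\setminus I}),$$
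where $a$ and $b$ have degrees $k$ and $l$. Let $A=A(V)=\bigoplus_kA_k$ be the subalgebra generated by the linear forms.

Fix a basis of $V$, with coordinate forms $\ell_1,\dots,\ell_n$. The product $\prod\ell_i^{\alpha_i}$ takes the value $\prod\alpha_i!$ on tuples of basis vectors with multiplicities $\alpha$. It vanishes on all other tuples of basis vectors. Therefore
$$A\cong\mathbb F[\ell_1,\dots,\ell_n]/(\ell_1^p,\dots,\ell_n^p).$$
For symmetric $a$, the expression $a(v,\dots,v,x_{p+1},\dots,x_k)$ is linear in $v$. It follows that $A_k$ consists exactly of the symmetric forms that vanish whenever $p$ arguments coincide. In particular, fixing some arguments of a form in $A$ gives a form in $A$.

For a polynomial $f$ of degree at most $k$, let $[f]_k(x_1,\dots,x_k)=D_{x_1}\cdots D_{x_k}f$. This sends each monomial of degree $k$ to the corresponding product of the $\ell_i$. So $f\mapsto[f]_k$ maps onto $A_k$, its kernel consists of the polynomials of degree less than $k$, and $[fg]_{k+l}=[f]_k[g]_l$.

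For $T\in A_d$ with $d\ge2$, let $\operatorname{str}(T)$ be the least number of products $bc$ summing to $T$, where $b,c\in A$ are homogeneous of positive degree. Then
$$\operatorname{srk}_d(f)=\operatorname{str}([f]_d).$$

### Divided powers

For a symmetric $k$-linear form $g$, put $\gamma_0(g)=1$ and
$$\gamma_m(g)(x_1,\dots,x_{km})=\sum_{\{B_1,\dots,B_m\}}g(x_{B_1})\cdots g(x_{B_m}).$$
The sum is over unordered partitions of $[km]$ into sets of size $k$. For integer forms, $\gamma_m(g)=g^m/m!$. Lifting to the integers gives the standard identities
$$\gamma_m(g+h)=\sum_{i=0}^m\gamma_i(g)\gamma_{m-i}(h),\qquad \gamma_i(g)\gamma_j(g)=\binom{i+j}{i}\gamma_{i+j}(g),\tag{2}$$
$$\gamma_m(gh)=m!\,\gamma_m(g)\gamma_m(h),\qquad \gamma_m(\gamma_l(g))=\frac{(ml)!}{m!\,(l!)^m}\,\gamma_{ml}(g).\tag{3}$$
The last coefficient is prime to $p$ when $m$ and $l$ are powers of $p$. Also $\lambda\gamma_q(g)=\gamma_q(\lambda g)$ when $\lambda\in\mathbb F$ and $q$ is a power of $p$.

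Let $b,c\in A$ be homogeneous of positive degree. Then $\gamma_m(bc)$ equals $(bc)^m/m!$ for $m<p$, and it vanishes for $m\ge p$ by (3). Hence (2) gives
$$\gamma_m(b_1c_1+\dots+b_rc_r)\in b_1A+\dots+b_rA\qquad(m\ge1).\tag{4}$$
In particular, $\gamma_m(A_k)\subseteq A$ for $k\ge2$.

Define $\operatorname{str}^*(T)$ in the same way as $\operatorname{str}(T)$, but also allow summands $\gamma_p(g)$ with $g\in A_k$ and $k\ge2$. We need three properties.

**(a)** *If $g\in A_k$, $k,m\ge2$ and $\lambda\in\mathbb F$, then $\operatorname{str}^*(\lambda\gamma_m(g))\le1$.* If $m$ is not a power of $p$, then $\binom mi\not\equiv0 \pmod p$ for some $0<i<m$, and (2) applies. Otherwise $\gamma_m(g)$ is a multiple of $\gamma_p(\gamma_{m/p}(g))$.

**(b)** *If $\operatorname{str}^*(T)\le r$, then $T=T'+\gamma_p(g)$ with $\operatorname{str}(T')\le r$ and $g\in A_{d/p}$. The last term is absent unless $p\mid d$ and $d\ge2p$.* Indeed, divided powers can be merged one at a time, because $\gamma_p(g)+\gamma_p(h)-\gamma_p(g+h)\in gA$.

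**(c)** *If $V'\subseteq V$ has codimension $t$, then $\operatorname{str}^*(T)\le\operatorname{str}^*(T|_{V'})+t$.* Indeed, restriction $A(V)\to A(V')$ is onto and commutes with divided powers, and its kernel is generated by $t$ linear forms.

The algebraic half of the proof is the following theorem.

**Theorem 4.** Let $T\in A_d$, where $d\ge2$, and let $r=\operatorname{PR}(T)$. Then $\operatorname{str}^*(T)=O\big(r^{2^{\kappa-1}}\big)$. If $d\le5$, then $\operatorname{str}^*(T)=O(r)$.

### Two lemmas

**Lemma 5.** Let $2\le k\le d$. Let $P_1,\dots,P_R$ be polynomials on $V^k$ of degree less than $k$ that vanish at $0$. If $g\in\mathcal T_k$ vanishes on their common zero set $Z$, then $\operatorname{PR}(g)=O(R)$.

*Proof.* By Warning's theorem,
$$p^{-kR}\le\mathbb E_x\,e(g(x))1_Z(x)=\mathbb E_{\lambda\in\mathbb F^R}\,\mathbb E_x\,e\Big(g(x)+\sum_i\lambda_iP_i(x)\Big).$$
So $\operatorname{bias}(g+P)\ge p^{-kR}$ for some $P$ of degree less than $k$. Apply (1) to $g+P$, taking $W_i$ to be the $i$th factor of $V^k$. This gives $\operatorname{AR}(g)\le k2^kR$, and [CY] finishes the proof. ∎

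**Lemma 6.** Suppose that $\deg f\le d$, $a\in A_d$ and $\operatorname{str}([f]_d-a)\le r$. Then some $f'$ of degree at most $d$ satisfies $[f']_d=a$ and $\operatorname{bias}(f')\ge p^{-r}\operatorname{bias}(f)$.

*Proof.* Write $[f]_d-a=\sum_{i\le r}b_ic_i$ and lift $b_i,c_i$ to polynomials $G_i,H_i$. For $\lambda,\mu\in\mathbb F^r$ put
$$f_{\lambda,\mu}=f-\sum_i(G_i-\lambda_i)(H_i-\mu_i).$$
Then $[f_{\lambda,\mu}]_d=a$. Since $\sum_{y,z\in\mathbb F}e(-yz)=p$, we have $\sum_{\lambda,\mu}e(f_{\lambda,\mu}(x))=p^re(f(x))$ for every $x$. So one of these $p^{2r}$ polynomials has the required bias. ∎

## 3. Symmetric decompositions in all degrees

Suppose that subspaces $M_k\subseteq\mathcal T_k$ are given for $1\le k<d$, each invariant under permuting the arguments. For a partition $\mathcal P$ of $[d]$ into at least two blocks, put $M_{\mathcal P}=\bigotimes_{B\in\mathcal P}M_{|B|}$. We identify this space with the span of the forms $\prod_{B\in\mathcal P}g_B(x_B)$, where $g_B\in M_{|B|}$.

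A *$(j,r)$-presentation* of $T\in\mathcal T_d$ consists of such subspaces, of total dimension at most $r$, together with an expression
$$T=\sum_{|\mathcal P|\ge j}T_{\mathcal P},\qquad T_{\mathcal P}\in M_{\mathcal P}.$$
Every $T$ has a $(2,O(\operatorname{PR}(T)))$-presentation.

The next proof compares decompositions by evaluating them at points where the unwanted factors vanish. Milićević uses arguments of this kind in [M2].

**Proposition 7.** Let $j\ge2$ and $r\ge1$, and suppose that $T\in A_d$ has a $(j,r)$-presentation. Then there are a subspace $V'$ of codimension at most $r$ and a form $S\in A_d(V')$ such that $\operatorname{str}^*(S)\le dr$ and $T|_{V'}-S$ has a $(j+1,O(r^2))$-presentation.

*Proof.* Restrict everything to the common kernel $V'$ of $M_1$. Now only partitions without singletons contribute.

Put $\rho=Cr$, where $C$ is sufficiently large in terms of $d$. For $2\le k<d$ define two subspaces of $M_k$:

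* $N_k$ is spanned by those $g\in M_k$ with $\operatorname{PR}(g)\le2\rho$.
* $L_k$ is spanned by those $g\in M_k$ with $\operatorname{PR}(g-\hat g)\le\rho$ for some $\hat g\in A_k$.

Both are permutation invariant. Let $\bar M_k=M_k/N_k$, and let $\bar L_k$ be the image of $L_k$ in it. If $g,\hat g$ are as in the definition of $L_k$, then $\operatorname{PR}(g-\sigma g)\le2\rho$ for every permutation $\sigma$. So permutations act trivially on $\bar L_k$.

Fix a partition $\mathcal P$ with exactly $j$ blocks and no singletons. Let $\bar T_{\mathcal P}$ be the image of $T_{\mathcal P}$ in $\bigotimes_{B\in\mathcal P}\bar M_{|B|}$. We use the following observation.

$(*)$ If $|\mathcal Q|\ge j$ and $\mathcal Q\ne\mathcal P$, then some block of $\mathcal Q$ contains no block of $\mathcal P$.

Indeed, otherwise $\mathcal Q$ has exactly $j$ blocks, each containing exactly one block of $\mathcal P$, and this forces $\mathcal Q=\mathcal P$.

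Let $J$ be a union of blocks of $\mathcal P$. Call a tuple of vectors $u=(u_i)_{i\in J}$ *separated* if $g(u_I)=0$ whenever $\emptyset\neq I\subseteq J$ contains no block of $\mathcal P$ and $g\in M_{|I|}$.

**Step 1.** *For each block $B\subseteq J$, let $\phi_B$ be a linear functional on $M_{|B|}$ that vanishes on $N_{|B|}$. Then $\bigotimes_{B\subseteq J}\phi_B$ is a linear combination of evaluations at separated tuples.*

We add one block at a time. Let $u$ be separated on $J$, and let $B$ be a new block, of size $k$. The tuple $(u,v)$ is separated on $J\cup B$ exactly when $v=(v_i)_{i\in B}$ satisfies a system of at most $2^dr$ equations. Each equation is multilinear in a nonempty proper subset of the $v_i$.

By Lemma 5, any $g\in M_k$ that vanishes on all solutions $v$ lies in $N_k$. By duality, $\phi_B$ is a linear combination of evaluations at solutions. Apply this to each $u$ occurring in the expansion for $J$. The result is an expansion for $J\cup B$.

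**Step 2.** *The family $(\bar T_{\mathcal P})_{|\mathcal P|=j}$ is equivariant: $\sigma\bar T_{\mathcal P}=\bar T_{\sigma\mathcal P}$ for every permutation $\sigma$ of $[d]$.*

If $u$ is separated on $[d]$, then $T(u)=T_{\mathcal P}(u)$ by $(*)$. By Step 1, $\bar T_{\mathcal P}$ is therefore determined by $T$ and the spaces $M_k$. It does not depend on the chosen expression for $T$. Since $T$ is symmetric, $\sum_{\mathcal Q}\sigma T_{\mathcal Q}$ is another such expression, and the claim follows.

**Step 3.** *We have $\bar T_{\mathcal P}\in\bigotimes_{B\in\mathcal P}\bar L_{|B|}$.*

Fix $B\in\mathcal P$, put $k=|B|$, and let $u$ be separated on $[d]\setminus B$. For $\mathcal Q\ne\mathcal P$, consider the $k$-linear form $T_{\mathcal Q}(x_B,u)$.

* If $B$ lies inside one block of $\mathcal Q$, then the block provided by $(*)$ is disjoint from $B$. So the form is zero.
* Otherwise some $I\in\mathcal Q$ meets $B$ in a nonempty proper subset of $B$. Expanding the $I$-factor in a basis of $M_{|I|}$ shows that the form has partition rank at most $r$.

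Thus $T_{\mathcal P}(x_B,u)\in M_k$ differs from $T(x_B,u)\in A_k$ by a form of partition rank at most $d^dr\le\rho$. So it lies in $L_k$. By Step 1, every contraction of $\bar T_{\mathcal P}$ with functionals on the factors other than $B$ lies in $\bar L_k$. This holds for every $B$, which proves the claim.

**Step 4: construction of $S$.** Choose forms $g_i\in M_{k_i}$, for $1\le i\le m\le r$, whose images $\bar g_i$ form bases of the spaces $\bar L_k$. We choose them from the defining spanning sets, so that $\operatorname{PR}(g_i-\hat g_i)\le\rho$ for some $\hat g_i\in A_{k_i}$. By Step 3,
$$\bar T_{\mathcal P}=\sum_\iota c(\mathcal P,\iota)\bigotimes_{B\in\mathcal P}\bar g_{\iota(B)},$$
where $\iota:\mathcal P\to[m]$ ranges over labellings with $k_{\iota(B)}=|B|$.

The $\bar g_i$ are permutation invariant. So, by Step 2, $c(\mathcal P,\iota)$ is constant on orbits of labelled partitions. It therefore depends only on the multiplicities $\alpha_i=|\iota^{-1}(i)|$, and we denote it by $c_\alpha$. Define
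$$S=\sum_{|\mathcal P|=j}\sum_\iota c(\mathcal P,\iota)\prod_{B\in\mathcal P}\hat g_{\iota(B)}(x_B)=\sum_\alpha c_\alpha\prod_{i=1}^m\gamma_{\alpha_i}(\hat g_i).$$
All $k_i$ are at least $2$, so $S\in A_d$.

Group the terms on the right by their first nontrivial factor $\gamma_a(\hat g_i)$. There are at most $dr$ groups. The sum of each group is either a product of two elements of $A$ of positive degree, or a multiple of $\gamma_j(\hat g_i)$. By (a), $\operatorname{str}^*(S)\le dr$.

**Step 5: the remainder.** Choose a basis of each $N_k$ consisting of forms of partition rank at most $2\rho$. Call these forms and the differences $g_i-\hat g_i$ *exceptional*. There are at most $2r$ exceptional forms.

For $|\mathcal P|=j$, telescoping shows that
$$T_{\mathcal P}-\sum_\iota c(\mathcal P,\iota)\prod_{B\in\mathcal P}\hat g_{\iota(B)}(x_B)$$
is a linear combination of products over $\mathcal P$ with one exceptional factor. The other factors lie in the $M_k$ or are among the $\hat g_i$.

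Substitute a fixed shortest partition-rank decomposition for each exceptional form. Each of these products becomes a sum of products with $j+1$ blocks. The decompositions introduce $O(r\rho)=O(r^2)$ new factors in total. Adjoin these factors, their permutations and the $\hat g_i$ to the spaces $M_k$. This gives a $(j+1,O(r^2))$-presentation of $T-S$. ∎

*Proof of the first assertion of Theorem 4.* Start from a $(2,O(r))$-presentation and apply Proposition 7 for $j=2,\dots,\kappa$. The final remainder has a $(\kappa+1,R)$-presentation with $R=O(r^{2^{\kappa-1}})$.

Every partition with more than $\kappa$ blocks has a singleton. So the remainder vanishes on a subspace of codimension at most $R$. Adding up the costs and using (c) proves the assertion. For $d=2,3$ the bound is already linear. ∎

## 4. A linear bound in degrees four and five

The first lemma is a variant of a theorem of Flanders [F], valid over every field.

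**Lemma 8.** Suppose that every member of a linear space of bilinear forms on $V$ has rank at most $R$. Then all its members vanish on a common subspace of codimension at most $4R$.

*Proof.* We may assume that some member $g_0$ has rank exactly $R$. Let $X$ and $Y$ be its left and right kernels. Suppose that a member $g$ has rank $t$ on $X\times Y$.

Choose $t$-dimensional subspaces $X_0\subseteq X$ and $Y_0\subseteq Y$ on which $g$ is nondegenerate. Put $X_1=\{x:g(x,Y_0)=0\}$ and $Y_1=\{y:g(X_0,y)=0\}$. Both $g$ and $g+g_0$ are block diagonal with respect to $V=X_0\oplus X_1=Y_0\oplus Y_1$. So both have rank at most $R-t$ on $X_1\times Y_1$. Their difference $g_0$ has rank $R$ there, whence $t\le R/2$.

Restrict to $X\cap Y$ and repeat. The total codimension is at most $2R+R+R/2+\dots=4R$. ∎

**Lemma 9.** Let $M$ be a space of bilinear forms on $V$, closed under transposition, with $\dim M\le r$. There are a vector $u\in V$ and a subspace $V'$ of codimension at most $5r$ with the following properties.

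1. $g(x,u)=g(u,x)=0$ for all $g\in M$ and $x\in V'$.
2. Every linear functional on $M$ that factors through $M|_{V'}$ has the form $g\mapsto g(z,u)$ for some $z\in V$.
3. If forms $U_{\mathcal P}\in M\otimes M$, indexed by the three pairings $\mathcal P$ of $[4]$, sum to zero in $\mathcal T_4(V)$, then each vanishes on $V'$.

*Proof.* For random $u$, the probability that $g(\cdot,u)=0$ is $p^{-\operatorname{rank}g}$. By a union bound, we can choose $u$ so that every member of $M_u=\{g\in M:g(\cdot,u)=0\}$ has rank at most $r$.

By Lemma 8, $M_u$ vanishes on a subspace of codimension at most $4r$. Intersect it with the kernels of the forms $g(\cdot,u)$, $g\in M$, to obtain $V'$. Then (1) holds. A functional as in (2) vanishes on $M_u$, so (2) follows by duality.

For (3), evaluate the relation at $(z,u,x_3,x_4)$ with $z\in V$ and $x_3,x_4\in V'$. By (1), only $U_{12|34}$ survives. By (2), its restriction to $V'$ is zero. The other pairings are treated in the same way. ∎

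Symmetric bilinear forms lie in $A_2$ when $p$ is odd. When $p=2$, the map $x\mapsto g(x,x)$ is linear for symmetric $g$. So in all cases:

$(\dagger)$ Any $r$ symmetric bilinear forms lie in $A_2$ after restriction to a subspace of codimension at most $r$.

*Proof of the second assertion of Theorem 4.* Let $r_0=\operatorname{PR}(T)\ge1$, and take a $(2,r)$-presentation with $r=O(r_0)$. By (c), we may restrict to subspaces of codimension $O(r)$. In particular, we may assume $M_1=0$.

**Degree four.** Here $T=\sum T_{\mathcal P}$ over the three pairings. Take $V'$ from Lemma 9 for $M_2$. Applying Lemma 9(3) to $T-\sigma T=0$ shows that the family $(T_{\mathcal P}|_{V'})$ is equivariant.

Hence, on $V'$, we have $T_{12|34}=\sum_{i,j} c_{ij}\,g_i\otimes g_j$ with $c_{ij}=c_{ji}$, where the $g_i$ form a basis of the symmetric members of $M_2|_{V'}$. It follows that
$$T|_{V'}=\sum_{i<j}c_{ij}g_ig_j+\sum_ic_{ii}\gamma_2(g_i).$$
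By $(\dagger)$, (a) and (c), $\operatorname{str}^*(T)=O(r)$.

**Degree five.** We use the rank-halving strategy of [MZ2, CY]. We will restrict to a subspace of codimension $O(r)$ and subtract $O(r)$ products in $A$, leaving a form of partition rank at most $r_0/2$. Iterating and summing a geometric series then proves the theorem.

*Removing the cubic factors.* We have $T=\sum_{|K|=2}T_K$, where $T_K\in M_2\otimes M_3$ corresponds to the partition $\{K,[5]\setminus K\}$. Take $u$ and $V'$ from Lemma 9 for $M_2$.

Let $M$ be spanned by the restrictions to $V'$ of $M_2$ and of the forms $h(u,\cdot,\cdot)$ with $h\in M_3$. Then $M$ is closed under transposition and $\dim M\le r$. Let $J\subseteq\mathcal T_3(V')$ be spanned by the forms $g(x_a,x_b)\ell(x_c)$, where $g\in M$, $\ell$ is linear and $\{a,b,c\}=[3]$.

For every $z\in V$, we have the following congruence of trilinear forms on $V'$:
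$$T(z,u,x_3,x_4,x_5)\equiv T_{\{1,2\}}(z,u,x_3,x_4,x_5)\pmod J.$$
Indeed, the terms with $K=\{2,c\}$, $c\ge3$, vanish by Lemma 9(1). The terms with $2\notin K$ lie in $J$. The analogous congruence holds for every pair of positions.

By Lemma 9(2), the images $\bar T_K\in M_2|_{V'}\otimes(\mathcal T_3(V')/J)$ are determined by $T$, so they are equivariant. Since $T(z,u,\cdot,\cdot,\cdot)\in A_3$, their second factors lie in the image of $A_3$. Thus $\bar T_K=\sum_{i\le r}g_i\otimes\bar h_i$ for all $K$, with the same symmetric forms $g_i$ and the same $h_i\in A_3(V')$.

Apply $(\dagger)$ and subtract $\sum g_ih_i$. After renaming the space and the form, we have $T\in A_5(V)$ with
$$T=\sum_{\mathcal P\text{ of type }(2,2,1)}T_{\mathcal P},\qquad T_{\mathcal P}\in M\otimes M\otimes V^*.$$

*Regularizing $M$.* Fix a small absolute constant $\varepsilon>0$. Restrict to a subspace $W$ that minimizes $\dim M|_W+\varepsilon\operatorname{codim}W$. Its codimension is at most $r/\varepsilon$. Rename $W$ as $V$. By minimality, restricting to any subspace of codimension $t$ now kills a subspace of $M$ of dimension at most $\varepsilon t$. The constants in the bounds $O(\varepsilon r)$ below do not depend on $\varepsilon$.

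We claim that if $\sum U_{\mathcal P}=0$ with $U_{\mathcal P}\in M\otimes M\otimes V^*$, then there is $N\subseteq M$ of dimension $O(\varepsilon r)$ such that every $U_{\mathcal P}$ vanishes in $(M/N)\otimes(M/N)\otimes V^*$.

To see this, fix $x_5=v$ and restrict the other arguments to the common kernel of the forms $g(\cdot,v)$, $g\in M$. Only the three partitions with singleton $\{5\}$ survive. By Lemma 9(3), each corresponding tensor $U_{\mathcal P}(\cdot,v)\in M\otimes M$ vanishes on a subspace of $V$ of codimension at most $6r$. It therefore lies in $K_v\otimes M+M\otimes K_v$ for some $K_v\subseteq M$ with $\dim K_v\le6\varepsilon r$. So it has rank at most $12\varepsilon r$ as a bilinear form on $M^*$.

These forms depend linearly on $v$. By Lemma 8, they all vanish on one subspace of $M^*$ of codimension at most $48\varepsilon r$. The same argument works for the other positions of the singleton. The sum of the annihilators of these subspaces, over all $\mathcal P$, is the required $N$.

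*Halving the rank.* Apply the claim to $T-\sigma T=0$ for every permutation $\sigma$ of $[5]$. We obtain $N\subseteq M$, closed under transposition and of dimension $O(\varepsilon r)$, modulo which the family $(T_{\mathcal P})$ is equivariant. In particular, the two bilinear factors of $T_{\mathcal P}$ lie, modulo $N$, in
$$L=\{g\in M:g-g^{\mathsf T}\in N\}.$$
The symmetric forms have codimension at most $\dim N$ in $L$. Enlarge $N$ by a complement to them in $L$. It remains closed under transposition and of dimension $O(\varepsilon r)$.

Modulo the enlarged $N$, we can write $T_{12|34|5}=\sum_{i,j} g_i\otimes g_j\otimes\ell_{ij}$, where the $g_i\in M$ are symmetric and linearly independent modulo $N$. Equivariance gives $\ell_{ij}=\ell_{ji}$. Put
$$S=\sum_{i<j}g_ig_j\ell_{ij}+\sum_i\gamma_2(g_i)\ell_{ii}.$$
By equivariance, $T-S$ is a sum of products that each have a factor in $N$. Hence $\operatorname{PR}(T-S)\le\binom52\dim N\le r_0/2$, provided $\varepsilon$ is small enough. After the restriction $(\dagger)$, $S$ is a sum of at most $2r$ products in $A$. This completes the halving step. ∎

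## 5. Divided powers of high-rank forms are unbiased

The next proof is a dimension count in the spirit of Smolensky [S]. A different blockwise extension of his method appears in [CHL+]. Our tensor-product step is an explicit instance of the standard fact that, over a Hopf algebra, a free module tensored with any module is free.

**Proposition 10.** Let $d=kq$, where $k\ge2$ and $q\ge p$ is a power of $p$. Suppose that $\deg f\le d$, that $[f]_d=\gamma_q(g)$ with $g\in A_k$, and that $\operatorname{bias}(f)\ge p^{-s}$ with $s\ge1$. Then $\operatorname{PR}(g)=O(s^{k-1})$.

*Proof.* Here $p\le d$, so constants may depend on $p$.

Call a sequence of subspaces $E_1,\dots,E_N$ of dimension at most $k$ *orthogonal* if both of the following hold:

* $g|_{E_t}\ne0$ for every $t$;
* $g(x_1,\dots,x_k)=0$ whenever $x_i\in E_{t_i}$ and the $t_i$ are not all equal.

It suffices to prove that every orthogonal sequence has length $N=O(s)$. To see this, take a longest sequence and fix bases of its subspaces. For $u\in V^k$, impose the equations
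$$g(v_1,\dots,v_i,u_{a_1},\dots,u_{a_{k-i}})=0,$$
where $1\le i<k$, the $v$'s are any of the chosen basis vectors, and $a_1,\dots,a_{k-i}\in[k]$. These are $O(N^{k-1})$ homogeneous equations of degree between $1$ and $k-1$. A solution with $g(u)\ne0$ would span a subspace extending the sequence. So $g$ vanishes on all solutions, and Lemma 5 gives $\operatorname{PR}(g)=O(N^{k-1})$.

**Reduction to a direct sum.** Fix an orthogonal sequence. Put $m=pq-1$, $w=(p-1)q$ and $\nu=\lfloor N/m\rfloor$. We may assume $\nu\ge1$. Form $\nu$ disjoint groups of $m$ subspaces $E_t$. Let $U_i$ be the external direct sum of the $i$th group, and let $U=\bigoplus_i U_i$.

By orthogonality, the pullback of $g$ under the sum map $\pi:U\to V$ is $h=h_1+\dots+h_\nu$. Here $h_i\in A_k(U_i)$ is the sum of the forms $g|_{E_t}$ in the $i$th group. By averaging over $x\in V$, some polynomial $F(y)=f(x+\pi y)$ on $U$ satisfies
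$$\operatorname{bias}(F)\ge p^{-s},\qquad [F]_d=\gamma_q(h).$$
The component of $\gamma_m(h_i)$ of degree $k$ in each of its $m$ summands $E_t$ is the product of the corresponding forms $g|_{E_t}$. These are nonzero and involve disjoint variables. Hence $\gamma_m(h_i)\ne0$.

**A rank estimate.** Put $\eta=(1-p^{-km})^\nu$. We claim that multiplication by $\gamma_w(h)$ on $A(U)$ has rank at least $(1-\eta)|U|/p$.

By a *module* we mean a finite-dimensional vector space with operators $z_0=1,z_1,\dots,z_w$. On a tensor product of modules, $z_a$ acts as $\sum_bz_b\otimes z_{a-b}$. Make $X_i=A(U_i)$ a module by letting $z_a$ multiply by $\gamma_a(h_i)$. By (2), the operator $z_w$ on $A(U)=X_1\otimes\dots\otimes X_\nu$ is multiplication by $\gamma_w(h)$.

Let $Y_i\subseteq X_i$ be spanned by $\gamma_0(h_i),\dots,\gamma_m(h_i)$. By Lucas's theorem, $\binom ml\not\equiv0\pmod p$ for $0\le l\le m$. So (2) shows that these elements are all nonzero. They have distinct degrees, so $\dim Y_i=pq$. Also $\binom{a+l}{a}\equiv0\pmod p$ when $a,l\le m<a+l$. So $Y_i$ is a submodule.

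Let $X$ be any module, $x\in X$ and $0\le l<q$. Since $\binom{w+l}{w}\equiv1\pmod p$,
$$z_w\big(\gamma_l(h_i)\otimes x\big)\in\gamma_{w+l}(h_i)\otimes x+\sum_{a<w+l}\gamma_a(h_i)\otimes X .$$
By triangularity, $z_w$ is injective on $\bigoplus_{l<q}\gamma_l(h_i)\otimes X$. Its rank on $Y_i\otimes X$ is therefore at least $\dim(Y_i\otimes X)/p$.

Now $A(U)$ has a filtration by submodules whose successive quotients are
$$(X_1/Y_1)\otimes\dots\otimes(X_{i-1}/Y_{i-1})\otimes Y_i\otimes X_{i+1}\otimes\dots\otimes X_\nu\qquad(1\le i\le\nu)$$
and finally $\bigotimes_i(X_i/Y_i)$. Since $\dim X_i\le p^{km}$, the final quotient has dimension at most $\eta\dim A(U)=\eta|U|$. The rank of $z_w$ is at least the sum of its ranks on these quotients. This proves the claim.

**From rank to equidistribution.** Fix $c\in\mathbb F$. The indicator function of $\{F=c\}$ is $P=1-(F-c)^{p-1}$. We have
$$[P]_{(p-1)d}=-\gamma_q(h)^{p-1},$$
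which is a nonzero scalar multiple of $\gamma_w(h)$, by (2) and Lucas's theorem.

Choose homogeneous elements $a_j\in A(U)$ such that the products $\gamma_w(h)a_j$ form a basis of $\gamma_w(h)A(U)$. Lift the $a_j$ to polynomials $P_j$. The functions $PP_j$ have linearly independent leading forms, so they are linearly independent. They are all supported on $\{F=c\}$. Therefore
$$\Pr[F=c]\ge(1-\eta)/p\qquad\text{for every }c\in\mathbb F .$$
It follows that $p^{-s}\le\operatorname{bias}(F)\le\eta$. Hence $\nu=O(s)$, and so $N=O(s)$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* We construct polynomials $f_0,f_1,\dots$ of degree at most $d$ such that
$$[f_i]_d=\gamma_{p^i}(g_i),\qquad g_i\in A_{k_i},\quad k_i=d/p^i\ge2,\qquad \operatorname{bias}(f_i)\ge p^{-s_i}.$$
Start with $f_0=f$, $g_0=[f]_d$ and $s_0=s$. By (1) and [CY], $\operatorname{PR}(g_0)=O(s)$. For $i\ge1$, Proposition 10 gives $\operatorname{PR}(g_i)=O(s_i^{k_i-1})$.

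Given $f_i$, put $r_i=\operatorname{str}^*(g_i)$. By (b), we can write
$$g_i=\sum_{l\le r_i}b_lc_l+\gamma_p(g').$$
If the last term is absent, then (4) gives $\operatorname{str}([f_i]_d)\le r_i$, and we stop.

Otherwise, (2) and (4) show that $[f_i]_d-\gamma_{p^i}(\gamma_p(g'))$ lies in $\sum_lb_lA$. So it is a sum of at most $r_i$ products. By (3), $\gamma_{p^i}(\gamma_p(g'))=\gamma_{p^{i+1}}(g_{i+1})$ for a scalar multiple $g_{i+1}$ of $g'$. Lemma 6 now provides $f_{i+1}$, with $s_{i+1}=s_i+r_i$.

The process stops after at most $\log_2d$ steps, and $\operatorname{srk}_d(f)\le\sum_ir_i$.

By Theorem 4, $r_0=O(s^{2^{d/2}})$. Since $(k-1)2^{\lfloor k/2\rfloor-1}\le2^k$, we also have $r_i=O(s_i^{2^{k_i}})$ for $i\ge1$. The overall exponent of $s$ is thus at most
$$2^{d/2+k_1+k_2+\cdots}\le2^{3d/2}<3^d .$$

If $d\le5$, then $r_0=O(s)$ by Theorem 4. A second step occurs only for $(d,p)=(4,2)$. In that case $k_1=2$, so $r_1=O(s_1)=O(s)$, and the process stops. ∎

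*Proof of Theorem 2.* We lower the degree one step at a time while retaining the bias on a variety. The Fourier step below is the averaging identity used by Milo and Moshkovitz [MM].

For $k=d,d-1,\dots,\kappa$ we construct a polynomial $f_k$ of degree at most $k$ and a list $\mathcal G_k$ of $R_k$ polynomials of degree at most $\kappa$. Writing $Z_k$ for the common zero set of $\mathcal G_k$, we require
$$f-f_k=\sum_{G\in\mathcal G_k}GH_G,\qquad \deg G+\deg H_G\le d,\qquad \big|\mathbb E\,e(f_k)1_{Z_k}\big|\ge p^{-s-R_k}.$$
Start with $f_d=f$ and the empty list.

Let $k>\kappa$. Expanding $1_{Z_k}$ in characters gives a polynomial $F=f_k+\sum_{G\in\mathcal G_k}\lambda_GG$ with bias at least $p^{-s-R_k}$. It has degree at most $k$ and agrees with $f_k$ on $Z_k$. By Theorem 1 it has a strong-rank decomposition
$$F=\sum_{i\le r}G_iH_i+Q,\qquad r=O\big((s+R_k)^{c_k}\big),\quad \deg Q<k .$$
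We order each pair so that $\deg G_i\le k/2$.

Partition $Z_k$ according to the values of $G_1,\dots,G_r$. For some $a\in\mathbb F^r$, the part $Z_{k-1}$ on which all $G_i=a_i$ satisfies $|\mathbb E\,e(F)1_{Z_{k-1}}|\ge p^{-s-R_k-r}$. Append the polynomials $G_i-a_i$ to the list, and put $f_{k-1}=Q+\sum_i a_iH_i$. Then $\deg f_{k-1}<k$ and $F-f_{k-1}=\sum_i(G_i-a_i)H_i$, so all the requirements hold.

At the end, $R_\kappa=O(s^{c'_d})$ and $Z_\kappa$ is nonempty. Choose $x_0\in Z_\kappa$, so that $f_\kappa(x_0)=f(x_0)$. Append $f_\kappa-f_\kappa(x_0)$ to the list, with multiplier $1$. ∎

*Proof of Corollary 3.* We apply the greedy argument of Cohen and Tal [CT] to the polynomials $G_1,\dots,G_R$ of Theorem 2. Choose a maximal linearly independent sequence $u_1,\dots,u_t$ such that every $G_i(x_0+\sum_j y_ju_j)$ is zero as a formal polynomial in the $y_j$. Then $f$ is constant on $x_0+\operatorname{span}(u_1,\dots,u_t)$.

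For a further vector $v$, consider the coefficients of the monomials involving $y$ in $G_i(x_0+\sum_j y_ju_j+yv)$. These are $O(R(t+1)^{\kappa-1})$ polynomials in $v$. They have degree at most $\kappa$ and vanish at $0$. By maximality, all their common zeros lie in the span of the $u_j$. Warning's theorem gives $n\le t+O(R(t+1)^{\kappa-1})$, and the corollary follows. ∎

## 7. Sharpness

**Theorem 1 is optimal for $d\le5$.** Let $f$ be a multilinear form on $V_1\times\dots\times V_d$, viewed as a polynomial on $\bigoplus_i V_i$. Then $f$ is the restriction of $[f]_d$ to $V_1\times\dots\times V_d$. Each shuffle product has partition rank at most $2^d$. Hence
$$\log_p\frac1{\operatorname{bias}(f)}=\operatorname{AR}(f)\le\operatorname{PR}(f)\le2^d\operatorname{srk}_d(f).$$
Analytic rank can be arbitrarily large, so no sublinear bound in $s$ holds in any degree.

**The exponent of $n$ in Corollary 3 is optimal.** We adapt an example suggested in [H]. Fix $p$, and let $G,H$ be independent uniformly random polynomials of degree at most $\kappa$. The expectation of $\mathbb E_x\,e(G(x)H(x))$ is $1/p$. So $\operatorname{bias}(GH)\ge1/(2p)$ with probability at least $1/(2p)$.

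On a fixed affine subspace of dimension $t$, the restrictions of $G$ and $H$ are again independent and uniform. The restriction of $G$ is zero with probability at most $p^{-\binom t\kappa}$.

If it is nonzero, the linear map $H\mapsto GH$ on that subspace has rank at least $\binom{t-\kappa}{\kappa}$. To see this, take the leading monomial of $G$ in a graded order, and multiply $G$ by the squarefree monomials of degree $\kappa$ that avoid its variables. The products have distinct leading monomials.

So $GH$ is constant on the subspace with probability at most $(p+1)p^{-\binom{t-\kappa}{\kappa}}$. There are at most $p^{n(t+1)}$ such subspaces. Take $t=\lceil Cn^{1/(\kappa-1)}\rceil$ with $C$ large in terms of $d$. For large $n$, a union bound gives a polynomial $GH$ of degree at most $d$ and bias at least $1/(2p)$ that is constant on no affine subspace of dimension $t$.
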